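\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\HMhat}{\widehat{HM}}
\newcommand{\HMbar}{\overline{HM}}
\newcommand{\spinc}{\operatorname{spin}^c}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Distinguishing smooth structures by embedded $3$-manifolds}
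\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set of closed $3$-manifolds that embed smoothly in a closed simply connected $4$-manifold of simple type determines its Seiberg--Witten basic classes up to finite ambiguity. In fact a single hyperbolic $3$-manifold suffices, with no condition on how it is embedded. It follows that embedded $3$-manifolds distinguish infinitely many smooth structures on the $K3$ surface, and on many other $4$-manifolds. We also find two smooth structures on the $K3$ surface, each of which contains a $3$-manifold that does not embed in the other.
\end{abstract}
\maketitle

\section{Introduction}
For a closed smooth $4$-manifold $X$, let $\cE(X)$ be the set of closed connected orientable $3$-manifolds that embed smoothly in $X$. This is one of the most elementary invariants of a smooth structure, and the basic problem is to decide how much of the smooth structure it remembers. The difficulty is that $\cE(X)$ records no information about the embeddings. A $3$-manifold that was chosen to cut $X$ in some useful way may sit in a homeomorphic manifold with entirely different pieces on its two sides.

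In this paper, we prove two theorems about this problem. The first says that $\cE(X)$ determines the set $\cB(X)\subset H^2(X)$ of Seiberg--Witten basic classes up to finitely many possibilities. The second says that the sets $\cE(X)$ for two smooth structures on one manifold need not be nested.

\begin{theorem}\label{T:A}
Every closed oriented smooth $4$-manifold $X$ contains a closed hyperbolic $3$-manifold $Y$ with the following property. Consider all closed $4$-manifolds $X'$ such that
\begin{enumerate}
\item $H_1(X')=0$ and $b_2(X')\le b_2(X)$,
\item $b^+(X')>1$ and $X'$ has Seiberg--Witten simple type,
\item $Y$ embeds smoothly in $X'$.
\end{enumerate}
Then the pairs $(H^2(X'),\cB(X'))$ fall into finitely many isometry classes.
\end{theorem}

The simple type condition is conjectured to hold whenever $b^+>1$, and it holds in all of the examples below. Since $Y$ has a locally flat embedding in every manifold homeomorphic to $X$, the obstruction is a smooth one. Write $E(2)$ for the $K3$ surface, $E(2)_q$ for its logarithmic transform of multiplicity $q$, and $X_J$ for Fintushel--Stern surgery on $X$ using a knot $J$.

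\begin{corollary}\label{C:infinite}
\hfill
\begin{enumerate}
\item There is a hyperbolic $3$-manifold in $E(2)$ that embeds smoothly in only finitely many of the surfaces $E(2)_q$, and in no $E(2)_J$ for which the Alexander polynomial of $J$ has sufficiently large degree.
\item The function $q\mapsto \cE(E(2)_q)$ is finite-to-one. For odd $q$, these K\"ahler surfaces are all homeomorphic to $E(2)$.
\item Let $X$ be simply connected and of simple type, with $b^+(X)>1$ and $\cB(X)\ne\emptyset$. Suppose that $X$ contains a cusp neighborhood whose regular fiber has simply connected complement. Then $X$ has infinitely many smooth structures with pairwise distinct sets $\cE$.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{T:B}
There are smooth $4$-manifolds $A$ and $B$, both homeomorphic to the $K3$ surface, and closed hyperbolic $3$-manifolds $Y_A\subset A$ and $Y_B\subset B$, such that $Y_A$ does not embed smoothly in $B$ and $Y_B$ does not embed smoothly in $A$.
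\end{theorem}

Mukherjee~\cite{Mu} proposed using embedded $3$-manifolds to detect exotic structures, and did so for a pair of manifolds with boundary. Daemi, Lidman and Miller Eismeier~\cite{DLM} found $3$-manifolds that embed in no closed symplectic $4$-manifold. Every $3$-manifold embeds in a connected sum of copies of $S^2\times S^2$ (see~\cite{AGL}), so their examples separate a symplectic manifold from any manifold with enough such summands. We know of no earlier result in which $\cE$ takes infinitely many values on one closed topological manifold, or separates two homeomorphic K\"ahler surfaces, or separates $E(2)$ from an exotic copy. The parallel problem for the set of knots that are slice in $X$ is studied in~\cite{MMP,LP}.

The proofs have a topological step and a gauge-theoretic step. In Section~\ref{S:split} we construct $Y$ so that \emph{every} embedding of $Y$ in $X'$ has a positive definite manifold on one side and a negative definite manifold on the other. This is forced by signatures with twisted coefficients, whose use as embedding obstructions goes back to Gilmer--Livingston~\cite{GL} and Kawauchi~\cite{Ka}. The new point is to make the signature inequalities sharp on both sides at once. In Section~\ref{S:glue} we use the grading in monopole Floer homology to bound the square of a basic class on either side of $Y$. In a definite lattice, such a bound leaves finitely many vectors.

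\medskip
\noindent{\bf Conventions:} Manifolds are smooth, compact, connected and oriented, and embeddings are smooth unless we say otherwise. Homology has integer coefficients unless others are shown. In a closed $4$-manifold we identify $H_2$ with $H^2$ by duality. When we write $V_+\cup_Y V_-$, we mean that $\partial V_+=Y=-\partial V_-$.

\section{Splittings and signatures}\label{S:split}
Both theorems rest on the following proposition. For Theorem~\ref{T:A} the submanifold $N$ will be a ball, and for Theorem~\ref{T:B} it will be a Gompf nucleus.

\begin{proposition}\label{P:split}
Let $X$ be a closed $4$-manifold. Let $N\subset X$ be obtained from a $4$-ball by attaching $2$-handles (possibly none), and suppose that its intersection form is non-degenerate. Then there is a closed hyperbolic $3$-manifold $Y\subset X\setminus N$ such that
\begin{enumerate}
\item the triple cup product on $H^1(Y;\Q)$ vanishes,
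\item if $X'=V_+\cup_Y V_-$ is any closed $4$-manifold with $b_2(X')\le b_2(X)$, then
\[
b^+(V_+)+b^-(V_-)\ \ge\ b_2(X)-b_2(N).
\]
\end{enumerate}
\end{proposition}

Set $r=b_2(X)-b_2(N)$. We start with a hypersurface $Y_0$ and modify it along $r$ disks to get a hypersurface $Y_1$ with properties (1) and (2). Hyperbolicity is arranged at the end.

\subsection{The construction}
\begin{lemma}\label{L:disks}
There is a splitting $X=W_+\cup_{Y_0}W_-$, where $W_+$ contains $N$ in its interior and has non-degenerate intersection form, together with disjoint disks $\Delta_1,\dots,\Delta_r$ in $X\setminus N$ with the following properties.
\begin{enumerate}
\item Each $\Delta_a$ is properly embedded in $W_+$ or in $W_-$.
\item The curves $m_a=\partial\Delta_a$ are null-homologous in $Y_0$, and have pairwise linking number zero.
\item The framing of $m_a$ that extends over $\Delta_a$ is $-\lambda_a$, where $\lambda_a\ge r^2$.
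\end{enumerate}
\end{lemma}

\begin{proof}
Let $H'$ be the orthogonal complement of $H_2(N;\Q)$ in $H_2(X;\Q)$. Write it as an orthogonal sum $H'=P_+\oplus P_-$ of a positive and a negative definite subspace, and let $p=\dim P_+$. Extend the handle decomposition of $N$ to one of $X$, with no further $0$-handles and with one $4$-handle. Let $C'$ be the free abelian group on the new $2$-handles.

The handles of $N$ are cycles, so the orthogonal projections of the cycles in $C'$ span $H'$. Choose $p$ such cycles projecting to a basis of $P_+$. After replacing them by a basis for the saturation of their span, we may assume that they are part of a basis of $C'$. By sliding the new handles over one another, we may assume that they are handles. Let $W_+$ be the union of $N$, the $1$-handles, these $p$ handles, and a boundary collar. Let $W_-$ be the closure of the complement.

All the $2$-handles of $W_+$ are cycles, and $H_2(W_+;\Q)$ maps isomorphically to $H_2(N;\Q)\oplus P_+$. The image of $H_2(W_-;\Q)$ is the orthogonal complement of this subspace, which is $P_-$. Choose integral classes $\alpha_1,\dots,\alpha_p\in H_2(W_+)$ and $\alpha_{p+1},\dots,\alpha_r\in H_2(W_-)$ that map to orthogonal bases of $P_+$ and $P_-$. By taking multiples, arrange that $\lambda_a=|\alpha_a^2|\ge r^2$.

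Both $W_+$ and $W_-$ (turned upside down) are built from handles of index at most $2$. Hence $H_2(W_\pm,\partial W_\pm)$ is generated by the cocores of the $2$-handles. Represent the relative class of each $\alpha_a$ by parallel copies of cocores, using different copies for different $a$, and join the copies by bands along the boundary to get a disk $\Delta_a$. For $a\le p$, the coefficient of a cocore is the intersection number of $\alpha_a$ with the corresponding handle. So the cocores of $N$ are not used, and the disks miss $N$.

The curve $m_a$ is null-homologous because $\alpha_a$ is an absolute class. Suppose that $\Delta_a$ and $\Delta_{a'}$ lie on the same side $W$. Capping them off with Seifert surfaces shows that the linking number of $m_a$ and $m_{a'}$ in $\partial W$ is $-\alpha_a\cdot\alpha_{a'}$. For $a=a'$ the same formula gives the framing. Since $\partial W_-=-Y_0$, every framing is $-\lambda_a$ when measured in $Y_0$.

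It remains to deal with curves whose disks lie on opposite sides. Any isotopy of $m_{p+1}\cup\dots\cup m_r$ in $Y_0$ extends over $W_-$, and such an isotopy is free to cross $m_1,\dots,m_p$. Each crossing changes one linking number by $\pm1$, so all of these can be made zero.
\end{proof}

Let $b=b_1(Y_0)$, and fix an integer $k>b+b_2(X)$. Let $h=D^2\times D^2$ be a $2$-handle. Add $k$ small kinks to its core, each producing one positive double point. Let $h'\subset h$ be a regular neighborhood of this immersed disk, meeting $\partial h$ in the attaching region $S^1\times D^2$. This is one of Casson's kinky handles~\cite{Ca}. It is built on its attaching region from $k$ $1$-handles and one $2$-handle~\cite[\S6.1]{GS}. Let $F$ be the frontier of $h'$ in $h$, a $3$-manifold with boundary the torus $S^1\times S^1$.

Identify a tubular neighborhood of $\Delta_a$ with $h$ so that $\Delta_a$ is the cocore. We take this identification to preserve orientation if $\Delta_a\subset W_+$ and to reverse it if $\Delta_a\subset W_-$. In both cases it restricts to an orientation-preserving identification of $D^2\times S^1\subset\partial h$ with a neighborhood $\nu(m_a)\subset Y_0$. Let $F_a$ be the resulting copy of $F$, and set
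\[
Y_1=\Big(Y_0\setminus\bigcup_a \nu(m_a)\Big)\cup\bigcup_a F_a\ \subset\ X\setminus N,
\]
with corners smoothed.

We will compute the invariants of $Y_1$ using a cobordism $Z$ from $Y_0$ to $Y_1$, which need not lie in $X$. First attach a copy of $-h$ to $Y_0\times[0,1]$ along each $\nu(m_a)\times\{1\}$, using the identification above. The result $Z_0$ is the trace of surgery on the curves $m_a$ with framings $-\lambda_a$. Then glue a copy of $h'$ to each $-h$ by the identity of $S^1\times D^2$. This gives $Z$. It is built on $Y_0$ from $rk$ $1$-handles and $2r$ $2$-handles, and
\begin{equation}\label{E:wedge}
Z\ \simeq\ Z_0\vee\bigvee_{r}S^2\vee\bigvee_{rk}S^1 .
\end{equation}
The circles are the double point loops $x_{a,j}$, for $1\le a\le r$ and $1\le j\le k$.

Modulo $H_2(Y_0)$, the group $H_2(Z)$ has a basis of surfaces $G_a$, $S_a$. Here $G_a\subset Z_0$ is a capped-off Seifert surface for $m_a$, and $S_a$ is the immersed sphere formed by $D^2\times\{0\}\subset -h$ and the core of $h'$. The sphere $S_a$ lies in $-h\cup h=S^2\times D^2$, so its homological self-intersection is zero. Thus the intersection form of $Z$ is, apart from its radical, the orthogonal sum of the blocks
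\begin{equation}\label{E:block}
\begin{pmatrix}-\lambda_a&1\\1&0\end{pmatrix}.
\end{equation}
In particular $\sigma(Z)=0$.

These blocks also form the linking matrix of the $2r$ null-homologous curves along which $Y_1$ is obtained by surgery from $Y_0\#rk(S^1\times S^2)$. Since that matrix is unimodular, $H_1(Y_1)\to H_1(Z)$ is an isomorphism. So $b_1(Y_1)=b+rk$, and we identify $H^1(Y_1)$ with $H^1(Z)$.

The form of $W_+$ is non-degenerate, so $H^1(W_+;\Q)\to H^1(Y_0;\Q)$ is onto. Hence every class in $H^1(Y_1;\Q)$ extends over the manifold $W_+\cup_{Y_0}Z$, whose boundary is $Y_1$. It follows that the triple cup product of $Y_1$ vanishes.

\subsection{Twisted signatures}
Let $K\subset H^1(Y_1;\Q)$ consist of the classes whose extension to $Z$ vanishes on $Y_0$. This subspace has codimension $b$, and the numbers $\phi(x_{a,j})$ are coordinates on it. For $\phi\in K$, define
\[
\supp\phi=\{a : \phi(x_{a,j})\ne0\text{ for some }j\}\subset\{1,\dots,r\}.
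\]

\begin{lemma}\label{L:sig}
If $V$ is a $4$-manifold with $\partial V=Y_1$, and $\phi\in K$ extends over $V$, then $b^+(V)\ge|\supp\phi|$.
\end{lemma}

\begin{proof}
We may assume that $\phi\neq 0$ and that its extension to $V$ is integral. For a transcendental unit complex number $\omega$, let $\C_\omega$ be the local system with holonomy $\omega^{\phi(\gamma)}$ around a loop $\gamma$. Write $b_i^\omega$ for twisted Betti numbers. Write $\sigma_\omega$ and $\beta_\omega$ for the signature and rank of the twisted Hermitian intersection form, and $\beta$ for the rank of the ordinary intersection form.

\smallskip
\emph{Step 1: for a suitable $\omega$, we have $\sigma_\omega(Z)\le-2|\supp\phi|$.}
The local system is trivial on $Z_0$. By~\eqref{E:wedge}, the surfaces $G_a$ and $S_a$ still give a basis for $H_2(Z;\C_\omega)$ modulo the homology of $Y_0$. The only intersection numbers that change are the self-intersections of the $S_a$. This sphere has $k$ positive double points and normal Euler number $-2k$. Setting $t_{a,j}=\omega^{\phi(x_{a,j})}$, we find that its twisted self-intersection is
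\[
\sum_j\big(t_{a,j}+t_{a,j}^{-1}\big)-2k=-f_a,\qquad\text{where } f_a=\sum_j|1-t_{a,j}|^2 .
\]
So the block~\eqref{E:block} is replaced by
\[
\begin{pmatrix}-\lambda_a&1\\1&-f_a\end{pmatrix}.
\]
Its signature is always at most $0$, and is $-2$ if $\lambda_af_a>1$.

For an integer $d\ne0$, the set where $|1-\omega^d|\le1/r$ makes up at most $1/(2r)$ of the circle. Apply this to one non-zero $d=\phi(x_{a,j})$ for each $a\in\supp\phi$. We obtain a transcendental $\omega$ with $f_a>1/r^2$ for all such $a$. Since $\lambda_a\ge r^2$, this proves the claim. Fix this $\omega$.

\smallskip
\emph{Step 2: $\sigma(V)-\sigma_\omega(V)\ge2|\supp\phi|$.}
Extend $\phi$ by zero over $W_+$. This gives a flat unitary line bundle on the closed manifold $V\cup_{Y_1}-(W_+\cup Z)$. By the index theorem, the twisted and ordinary signatures of a closed manifold agree. Novikov additivity then gives
\[
\sigma_\omega(V)-\sigma(V)=\sigma_\omega(Z)-\sigma(Z)\le-2|\supp\phi| .
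\]

\emph{Step 3: $\beta_\omega(V)\le\beta(V)$.}
With either constant or twisted coefficients, the map $H_0(Y_1)\to H_0(V)$ is an isomorphism; in the twisted case both groups are zero. So the sequence
\[
H_2(V)\to H_2(V,Y_1)\to H_1(Y_1)\to H_1(V)\to H_1(V,Y_1)\to0
\]
is exact. The rank of the first map is the rank of the intersection form. Counting dimensions and using duality gives
\begin{equation}\label{E:ranks}
\begin{aligned}
\beta(V)&=\chi(V)-1+2b_1(V)-b_1(Y_1),\\
\beta_\omega(V)&=\chi(V)+2b_1^\omega(V)-b_1^\omega(Y_1).
\end{aligned}
\end{equation}

Since $\omega$ is transcendental, $b_1^\omega(V)$ is the rank of $H_1(V;\Q[t^{\pm1}])$ as a module over the principal ideal domain $\Q[t^{\pm1}]$. Apply the universal coefficient theorem at $t=1$. The module $H_0(V;\Q[t^{\pm1}])$ has the form $\Q[t^{\pm1}]/(t^d-1)$ with $d\neq0$, and so contributes a one-dimensional Tor term to $H_1(V;\Q)$. Therefore
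\[
b_1^\omega(V)\le b_1(V)-1 .
\]
On the other hand, $Z$ is built on $Y_1$ from $2$- and $3$-handles, so $H_1(Y_1;\C_\omega)$ maps onto $H_1(Z;\C_\omega)$. By~\eqref{E:wedge}, the latter has dimension $b+rk-1$. Therefore
\[
b_1^\omega(Y_1)\ge b_1(Y_1)-1 .
\]
Substituting these two inequalities in~\eqref{E:ranks} proves the claim.

\smallskip
Combining Steps 2 and 3, we get
\[
2b^+(V)=\sigma(V)+\beta(V)\ge\sigma(V)+\beta_\omega(V)\ge\sigma(V)-\sigma_\omega(V)\ge2|\supp\phi| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:split}]
We have already checked (1) for $Y_1$. To check (2), suppose that $X'=V_+\cup_{Y_1}V_-$, and let $R_\pm\subset H^1(Y_1;\Q)$ be the image of $H^1(V_\pm;\Q)$. By the Mayer--Vietoris sequence, $R_++R_-$ has codimension at most $b_2(X')\le b_2(X)$. Each $K\cap R_\pm$ has codimension at most $b$ in $R_\pm$. It follows that
\[
(K\cap R_+)+(K\cap R_-)
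\]
has codimension at most $b_2(X)+2b$ in $H^1(Y_1;\Q)$, and so codimension at most $b_2(X)+b<k$ in $K$.

For each $a$, the classes whose support omits $a$ form a subspace of codimension $k$ in $K$. Hence $a$ is in the support of some element of $K\cap R_+$ or of $K\cap R_-$. For generic $\phi_\pm\in K\cap R_\pm$, we therefore have
\[
\supp\phi_+\cup\supp\phi_-=\{1,\dots,r\}.
\]
Lemma~\ref{L:sig}, applied to $V_+$ and to $-V_-$, gives $b^+(V_+)+b^-(V_-)\ge r$.

Finally, Ruberman~\cite[Theorem 2.6]{Ru} showed that every closed $3$-manifold is invertibly homology cobordant to a hyperbolic one. That is, there is a homology cobordism $M$ from $Y_1$ to a hyperbolic manifold $Y$, and a cobordism $M'$ from $Y$ to $Y_1$ with $M\cup_YM'\cong Y_1\times[0,1]$. As in~\cite[\S7]{AR}, this embeds $Y$ in a collar of $Y_1$, and so in $X\setminus N$. Property (1) is invariant under homology cobordism. So is (2): given a splitting along $Y$, glue $-M$ to $V_+$ and $M$ to $V_-$ to get a splitting along $Y_1$ with the same Betti numbers and intersection forms.
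\end{proof}

\section{Basic classes and gluing}\label{S:glue}
We now bound the basic classes of a $4$-manifold in terms of a hypersurface $Y$. The bound must be independent of the two sides, so we first record what $Y$ says about their intersection forms.

Suppose that $\partial V=Y$. Let $\Lambda(V)$ be the quotient of $H_2(V)$ by the radical of its intersection form, let $\Lambda(V)^*$ be the dual lattice, and set $\tau(Y)=|\Tors H_1(Y)|$. A class $c\in H^2(V)$ whose restriction to $Y$ is torsion defines an element of $\Lambda(V)^*$, and $c^2\in\Q$ denotes the square of that element.

\begin{lemma}\label{L:lattice}
The group $\Lambda(V)^*/\Lambda(V)$ has order at most $\tau(Y)$. Consequently:
\begin{enumerate}
\item if $c^2\ne0$, then $|c^2|\ge1/\tau(Y)$;
\item for fixed $Y$, only finitely many definite lattices of a given rank occur as $\Lambda(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
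The cokernel $G$ of $H_2(V)\to H_2(V,Y)\cong H^2(V)$ is a subgroup of $H_1(Y)$. The cokernel of $H_2(V)\to\operatorname{Hom}(H_2(V),\Z)$ is the quotient of $G$ by a finite subgroup, and its torsion subgroup is $\Lambda(V)^*/\Lambda(V)$. This proves the bound, and (1) follows. For (2), there are only finitely many definite integral lattices of given rank and determinant~\cite[Chapter II]{MH}.
\end{proof}

\subsection{Monopole Floer homology}
We use the groups $\HMhat(Y,\ft)$ and $\HMbar(Y,\ft)$ of Kronheimer and Mrowka~\cite{KM}, with rational coefficients. They are modules over
\[
\bA(Y)=\Lambda^*H_1(Y;\Q)\otimes\Q[U],
\]
where $H_1(Y;\Q)$ has degree $-1$ and $U$ has degree $-2$. They are related by a module map $p_*\colon\HMhat\to\HMbar$. A $\spinc$ $4$-manifold $(V,\fs)$ with boundary $(Y,\ft)$ has a relative invariant $\psi(V,\fs)\in\HMhat(Y,\ft)$, the image of the generator of $\HMhat(S^3)$ under the cobordism $V\setminus B^4$. We fix compatible homology orientations throughout, and need the following facts.

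\begin{enumerate}
\item[(F1)] The group $\HMhat(Y,\ft)$ is zero for all but finitely many $\ft$. For torsion $\ft$ the groups are $\Q$-graded, $\HMhat(Y,\ft)$ vanishes in all sufficiently high degrees, and $p_*$ is an isomorphism in all sufficiently low degrees~\cite[\S\S3.1, 22, 28.3]{KM}.
\smallskip
\item[(F2)] The element $\psi(V,\fs)$ is annihilated by the kernel of $H_1(Y;\Q)\to H_1(V;\Q)$. If $b^+(V)>0$, then $p_*\psi(V,\fs)=0$. For torsion $\ft$, it is homogeneous of degree $\frac14c_1(\fs)^2$ plus a constant that depends only on $\chi(V)$, $\sigma(V)$ and $b_1(Y)$~\cite[\S\S3.4, 27.2, 28.3]{KM}.
\smallskip
\item[(F3)] Let $X$ be the union of $V$ and $V'$ along $Y$, with $b^+(V')\ge2$. Each $\spinc$ structure $\fs'$ on $V'$ extending $\ft$ determines a linear functional $\Phi$ on $\HMhat(Y,\ft)$ such that, for every $\fs$ extending $\ft$ and every $\xi\in\bA(Y)$,
\[
\Phi\big(\xi\cdot\psi(V,\fs)\big)=\sum_{\fu}\SW_X(\fu;\xi).
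\]
The sum is over the $\spinc$ structures on $X$ that restrict to $\fs$ and $\fs'$~\cite[\S\S3.5, 3.6, 27.3, 27.4]{KM}.
\smallskip
\item[(F4)] Suppose that $\ft$ is torsion and that the triple cup product of $Y$ vanishes. The Morse index on the torus of flat connections gives a finite filtration of $\HMbar(Y,\ft)$, whose $j$th graded piece is $\Lambda^jH^1(Y;\Q)\otimes\Q[U^{\pm1}]$. The action of $H_1(Y;\Q)$ lowers the filtration by one, and induces contraction on the graded pieces~\cite[\S\S33, 35.1]{KM}.
\smallskip
\item[(F5)] In the situation of (F4), suppose that $b^+(V)=0$. Then $p_*\psi(V,\fs)$ has filtration at most $b_1(V)$. Its image in that graded piece is, up to sign and a power of $U$, the image of the fundamental class of the Jacobian torus of $V$. This is the description of negative definite cobordism maps due to Lin and Miller Eismeier~\cite{LM}, applied to $V\setminus B^4$.
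\end{enumerate}

The next lemma is similar to arguments of Levine and Ruberman~\cite{LR} in Heegaard Floer homology.

\begin{lemma}\label{L:divide}
Suppose that the triple cup product of $Y=\partial V$ vanishes, that $b^+(V)=0$, and that $H^1(V;\Q)\to H^1(Y;\Q)$ is injective. If $\fs$ and $\fs_0$ restrict to the same torsion structure $\ft$, then
\[
p_*\psi(V,\fs)=\xi\cdot p_*\psi(V,\fs_0)\qquad\text{for some }\xi\in\bA(Y)[U^{-1}].
\]
\end{lemma}

\begin{proof}
Regard $R=H^1(V;\Q)$ as a subspace of $H^1(Y;\Q)$. Its annihilator $R^\perp$ is the kernel of $H_1(Y;\Q)\to H_1(V;\Q)$. Put $\theta=p_*\psi(V,\fs_0)$. By (F5), the leading term of $\theta$ is a generator of $\Lambda^{\mathrm{top}}R$ times a power of $U$.

We show that every $x\in\HMbar(Y,\ft)$ annihilated by $R^\perp$ is a multiple of $\theta$; by (F2), this suffices. The leading term of $x$ is annihilated by contraction with $R^\perp$, so it lies in $\Lambda^*R\otimes\Q[U^{\pm1}]$. Every element of $\Lambda^*R$ is a contraction of a generator of $\Lambda^{\mathrm{top}}R$. Hence there is a $\xi$ for which $x-\xi\theta$ has lower filtration than $x$. This difference is again annihilated by $R^\perp$, and we conclude by induction.
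\end{proof}

\subsection{A uniform bound}
Let $X$ be closed, with $H_1(X)=0$ and $b^+(X)>1$. Write $\SW_X(\fu)=\SW_X(\fu;1)$. Simple type means that $\SW_X(\fu;U^j)=0$ for all $\fu$ and all $j\ge1$. In that case every basic class has square $2\chi(X)+3\sigma(X)$.

If $Y$ splits $X$ into $V$ and $V'$, let $D\subset H^2(X)$ be the image of $H_2(Y)$, which is also the image of the Mayer--Vietoris map from $H^1(Y)$. Two $\spinc$ structures agree on both $V$ and $V'$ exactly when they differ by an element of $D$.

\begin{proposition}\label{P:bound}
Let $Y$ be a closed $3$-manifold with vanishing triple cup product, and let $n\ge0$. There is a constant $C=C(Y,n)$ with the following property. Suppose that $X$ has simple type, $H_1(X)=0$ and $b_2(X)\le n$, and that $Y$ splits $X$ into $V$ and $V'$ with $b^+(V')\ge2$. If $\fu$ is a $\spinc$ structure with
\begin{equation}\label{E:sum}
\sum_{d\in D}\SW_X(\fu+d)\ne0,
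\end{equation}
then
\begin{enumerate}
\item the image of $c_1(\fu)$ in $H^2(Y)/\Tors$ is zero or has divisibility at most $C$,
\item if that image is zero, then $|c_1(\fu|_V)^2|\le C$.
\end{enumerate}
\end{proposition}

The main case is that of a negative definite $V$. There we change the $\spinc$ structure on $V$ and appeal to simple type, as in the blow-up and rational blowdown arguments of~\cite{FS1,Fr}.

\begin{proof}
It suffices to treat each orientation of $Y$ separately, so assume that $\partial V=Y$. Let $\fs=\fu|_V$ and $\ft=\fu|_Y$. By (F3) and~\eqref{E:sum}, $\psi(V,\fs)\ne0$. So $\ft$ belongs to the finite set in (F1), which proves (1).

Now suppose that $\ft$ is torsion. By Mayer--Vietoris, the Betti numbers of $V$ are bounded in terms of $Y$ and $n$. So the degree of $\psi(V,\fs)$ differs from $\frac14c_1(\fs)^2$ by a bounded amount. Since $\HMhat(Y,\ft)$ vanishes in high degrees, $c_1(\fs)^2$ is bounded above.

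Suppose that $c_1(\fs)^2<-C$. We derive a contradiction when $C$ is large in terms of $Y$ and $n$. First, $\psi(V,\fs)$ lies in a degree in which $p_*$ is an isomorphism. So $p_*\psi(V,\fs)\ne0$, and $b^+(V)=0$ by (F2). By Lemma~\ref{L:lattice}, the negative definite lattice $\Lambda(V)$ belongs to a finite list. Let $\rho$ bound the covering radii of the lattices in this list. Choose $v\in H_2(V)$ within distance $\rho$ of $-\frac12c_1(\fs)$, and let $\fs_0$ be the result of adding the dual of $v$ to $\fs$. Then
\[
\fs_0|_Y=\ft\qquad\text{and}\qquad c_1(\fs_0)^2\ge-4\rho^2 .
\]

Since $H_1(X)=0$, the map $H^1(V;\Q)\to H^1(Y;\Q)$ is injective. Lemma~\ref{L:divide} gives $p_*\psi(V,\fs)=\xi\cdot p_*\psi(V,\fs_0)$, and we may take $\xi$ to be homogeneous of degree $\frac14\big(c_1(\fs)^2-c_1(\fs_0)^2\big)$. For large $C$ this is less than $-b_1(Y)$, so every monomial of $\xi$ contains a positive power of $U$. In particular $\xi\in\bA(Y)$. Since $p_*$ is injective in the degree of $\psi(V,\fs)$, we obtain
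\[
\psi(V,\fs)=\xi\cdot\psi(V,\fs_0).
\]
By (F3), the left side of~\eqref{E:sum} is then a sum of invariants $\SW_X(\fu_0;\xi)$. The monomials of $\xi$ that involve $H_1(Y;\Q)$ contribute nothing, because $H_1(X)=0$. What remains is a multiple of a positive power of $U$, and it contributes nothing because $X$ has simple type. This contradicts~\eqref{E:sum}.
\end{proof}

\section{Proof of Theorem~\ref{T:A}}
Let $Y$ be given by Proposition~\ref{P:split}, with $N$ a ball, and suppose that $X'$ is as in the theorem. Since $H_1(X')=0$, the hypersurface $Y$ separates, and we can write $X'=V_+\cup_YV_-$. Let $L_\pm$ be the image of $H_2(V_\pm)$ in the unimodular lattice $H=H_2(X')$. These two sublattices are orthogonal.

The space $L_+\otimes\Q$ contains a positive definite subspace $P_+$ of dimension $b^+(V_+)$, and $L_-\otimes\Q$ contains a negative definite subspace $P_-$ of dimension $b^-(V_-)$. By Proposition~\ref{P:split},
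\[
\dim P_++\dim P_-\ge b_2(X)\ge b_2(X').
\]
Hence $H\otimes\Q=P_+\oplus P_-$, and orthogonality forces $L_\pm\otimes\Q=P_\pm$. Thus $L_+\cong\Lambda(V_+)$ is positive definite and $L_-\cong\Lambda(V_-)$ is negative definite. By Lemma~\ref{L:lattice}, there are finitely many possibilities for each. Because
\[
L_+\oplus L_-\subset H\subset L_+^*\oplus L_-^*,
\]
there are finitely many possibilities for the triple $(H,L_+,L_-)$, up to isometry.

The image of $H_2(Y)$ lies in $L_+\cap L_-=0$. So $D=0$, and every class in $H^2(X')$ restricts to a torsion class on $Y$. Moreover $b^+(V_+)=b^+(X')\ge2$. We may therefore apply Proposition~\ref{P:bound}, with $V=V_-$, to any basic class $c$. Writing $c=c_++c_-$ with $c_\pm\in P_\pm$, we get $|c_-^2|\le C$. Then
\[
c_+^2=2\chi(X')+3\sigma(X')-c_-^2
\]
is bounded as well. Since $P_+$ and $P_-$ are definite, each triple $(H,L_+,L_-)$ has only finitely many vectors that satisfy these bounds. So it has only finitely many subsets that can be $\cB(X')$. \qed

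\begin{proof}[Proof of Corollary~\ref{C:infinite}]
Let $\delta(X')$ be the largest divisibility of a non-zero difference of basic classes of $X'$, or $0$ if there is none. By Theorem~\ref{T:A}, $\delta$ is bounded on the manifolds $X'$ of that theorem. Consequently, in a family of homeomorphic simply connected manifolds of simple type with $\delta\to\infty$, each member contains a hyperbolic $3$-manifold that embeds in only finitely many members.

The surface $E(2)_q$ has simple type, and its basic classes include $\pm(q-1)f$, where $f$ is the class of the multiple fiber~\cite{FS1}. Thus $\delta(E(2)_q)\ge2(q-1)$.

For $X$ as in (3), with regular fiber $T$, Fintushel and Stern~\cite{FS2} show that $X_J$ is homeomorphic to $X$ and that
\begin{equation}\label{E:FS}
\SW_{X_J}=\SW_X\cdot\Delta_J(e^{2T})\in\Z[H^2(X)].
\end{equation}
Here $\Delta_J$ is the symmetrized Alexander polynomial, and $X_J$ again has simple type. Restricting~\eqref{E:FS} to a coset of $\Z T$ that contains a basic class of $X$ shows that $\delta(X_J)\ge4\deg\Delta_J$. All three statements follow.
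\end{proof}

\section{Incomparable smooth structures}
To prove Theorem~\ref{T:B}, we leave one nucleus on one side of the hypersurface. The resulting $3$-manifold allows the basic classes to grow in one direction, and we show that it does not allow them to grow in three.

The surface $E(2)$ contains three disjoint Gompf nuclei $N_1$, $N_2$, $N_3$~\cite{GM}. Each is a $4$-ball with two $2$-handles and has unimodular intersection form. Their fibers $T_1$, $T_2$, $T_3$ are linearly independent, and all their intersection numbers vanish. Let $J_m$ be the $(m,1)$-cable of the trefoil, so that $\Delta_{J_m}(t)=t^m-1+t^{-m}$. Let $A_m$ be obtained from $E(2)$ by knot surgery with $J_m$ along $T_1$, and let $B_m$ be obtained by the same surgery along all three fibers. These manifolds are homeomorphic to $E(2)$ and have simple type. By~\eqref{E:FS},
\begin{equation}\label{E:Bm}
\SW_{B_m}=\prod_{i=1}^3\big(e^{2mT_i}-1+e^{-2mT_i}\big).
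\end{equation}

Let $Y_A\subset E(2)\setminus N_1$ be given by Proposition~\ref{P:split}, with $N=N_1$. It embeds in every $A_m$, because the surgery takes place inside $N_1$.

\begin{lemma}\label{L:three}
For all sufficiently large $m$, the manifold $Y_A$ does not embed in $B_m$.
\end{lemma}

\begin{proof}
Let $C=C(Y_A,22)$ and $\tau=\tau(Y_A)$. Take $m$ with $2m>C$ and $4m^2>C\tau$, and suppose that $B_m=V_+\cup_{Y_A}V_-$. Let $I\subset H_2(B_m;\Q)$ be the $3$-dimensional isotropic subspace spanned by the $T_i$.

Let $L_\pm\subset H_2(B_m;\Q)$ be the image of $H_2(V_\pm;\Q)$. By duality, each is the orthogonal complement of the other. Their intersection is the radical of both, and contains the image of $H_2(Y_A;\Q)$. Let $e$ be its dimension. Then
\[
b^+(V_+)+b^+(V_-)+e=3\qquad\text{and}\qquad b^-(V_+)+b^-(V_-)+e=19 .
\]
Proposition~\ref{P:split} gives $b^+(V_+)+b^-(V_-)\ge20$, so
\begin{equation}\label{E:slack}
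b^-(V_+)+b^+(V_-)+2e\le2 .
\end{equation}
There are two cases.

\smallskip
\emph{Case 1: $e=0$.} Here $H_2(B_m;\Q)=L_+\oplus L_-$ and $D=0$, and every cohomology class restricts to a torsion class on $Y_A$. One side has $b^+\ge2$; let $V$ be the other side. Let $T$ be any of the classes $T_i$ or $T_i+T_j$ with $i\ne j$. By~\eqref{E:Bm}, $2mT$ is a basic class, so Proposition~\ref{P:bound} gives $4m^2\,|(T|_V)^2|\le C$. By Lemma~\ref{L:lattice} and the choice of $m$, it follows that $(T|_V)^2=0$.

Thus the projection of $I$ to one of $L_\pm$ is isotropic. Since $I$ is isotropic, so is its projection to the other. An isotropic subspace of $L_+$ has dimension at most $b^-(V_+)$, and one of $L_-$ has dimension at most $b^+(V_-)$. Hence
\[
3=\dim I\le b^-(V_+)+b^+(V_-),
\]
which contradicts~\eqref{E:slack}.

\smallskip
\emph{Case 2: $e=1$.} By~\eqref{E:slack}, $b^-(V_+)=b^+(V_-)=0$, and so $b^+(V_+)=2$. The space $L_+$ is positive semidefinite with a $1$-dimensional radical, so it does not contain $I$. Since $L_+=L_-^\perp$, the images $g_i$ of the $T_i$ in the free abelian group $G=H^2(V_-)/\Tors$ are not all zero.

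The image of~\eqref{E:Bm} in $\Z[G]$ is $\prod_i(e^{2mg_i}-1+e^{-2mg_i})$. Each factor is non-zero, and the Newton polytope of the product is the sum of the segments $[-2mg_i,2mg_i]$. So the product has a non-zero coefficient at $2mg$ for some non-zero $g\in G$. Since $D$ restricts to zero on $V_-$, this coefficient is a sum of expressions of the form~\eqref{E:sum}. Hence there is a $\fu$ satisfying~\eqref{E:sum} whose first Chern class maps to $2mg$.

Apply Proposition~\ref{P:bound} with $V=V_-$. Since $2m>C$, part (1) shows that $g$ restricts to a torsion class on $Y_A$. So $g$ is a non-zero vector in the definite lattice $\Lambda(V_-)^*$, and Lemma~\ref{L:lattice} gives
\[
|c_1(\fu|_{V_-})^2|=4m^2|g^2|\ge4m^2/\tau>C .
\]
This contradicts part (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
By Lemma~\ref{L:three}, we can choose $B=B_m$ so that $Y_A$ does not embed in $B$. Let $Y_B\subset B$ be given by Theorem~\ref{T:A}. The manifold $A_l$ has the basic class $2lT_1$, so $Y_B$ does not embed in $A_l$ when $l$ is large. Take $A=A_l$ for such an $l$.
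\end{proof}

Our arguments control the basic classes but not the values of the invariants on them, and they only exclude a $3$-manifold from smooth structures whose basic classes are large. So they leave the following open.

\begin{question}
Does $\cE(X)$ distinguish infinitely many of the manifolds $E(2)_J$, as $J$ ranges over the twist knots? Is there a closed $3$-manifold that embeds smoothly in some exotic $K3$ surface but not in $E(2)$?
\end{question}

\end{document}
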